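\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Xb}{\mathbf X}
\newcommand{\Fi}{\mathcal F}
\newcommand{\Gi}{\mathcal G}
\newcommand{\Ei}{\mathcal E}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\li}{\langle}
\newcommand{\re}{\rangle}

\begin{document}

\title{Phase coexistence for the majority-vote process\\ on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
In the majority-vote process, each site adopts at rate one the majority opinion of its neighbours, except that with probability $q$ it does the opposite. On $\Z^2$ the process is not reversible and is not covered by Toom's stability theorem. It has been an open problem whether it has more than one invariant law for small $q>0$. We prove that it does, for the nearest-neighbour process with ties broken by a fair coin. The same holds for all small attractive finite range perturbations of zero-temperature Glauber dynamics that are invariant under spin flip and point reflection. The proof is an induction on scales. It shows that a diagonal interface stays thin and follows a stochastic heat equation with renormalised coefficients, which forces droplets to disappear.
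\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The majority-vote process}

A \emph{configuration} $\sigma$ assigns a spin $\pm1$ to each site $z\in\Z^2$, and $\sigma^z$ is $\sigma$ with the spin at $z$ reversed. A \emph{spin system} with rates $r(z,\sigma)\geq0$ is the Markov process with generator
\begin{equation}
\mathcal LF(\sigma)=\sum_{z\in\Z^2}r(z,\sigma)\{F(\sigma^z)-F(\sigma)\}.
\end{equation}
It is \emph{attractive} if the rate for a flip to $+1$ increases, and the rate for a flip to $-1$ decreases, with the other spins. An attractive system started from all minus or all plus converges to its lower or upper invariant law $\un\nu$ or $\ov\nu$, and it is ergodic if and only if $\un\nu=\ov\nu$ \cite[Section~III.2]{Lig85}.

Fix $\varrho\geq\frac12$. Let $r_0(z,\sigma)$ be $0$, $\frac12$, or $\varrho$ according to whether fewer than two, exactly two, or more than two of the four neighbours of $z$ disagree with $z$. These are the rates of \emph{zero-temperature Glauber dynamics}. The \emph{majority-vote process} with noise $q$ has the rates
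\begin{equation}\label{mv}
r=q+(1-2q)r_0\qquad\text{with }\varrho=1.
\end{equation}
More generally, we consider rates with the following properties.
\begin{equation}\label{ass}
\begin{array}{rl}
\text{(i)}&r\text{ is attractive, translation invariant, and of range at most }R_0.\\
\text{(ii)}&r(0,\cdot)\text{ is invariant under }\sigma\mapsto-\sigma\text{ and under }\sigma\mapsto\sigma(-\,\cdot).\\
\text{(iii)}&|r-r_0|\leq\eps.
\end{array}
\end{equation}

\begin{theorem}[Phase coexistence]\label{T:main}
For all $\varrho\geq\frac12$, $R_0\geq1$ and $\delta>0$, there exists an $\eps>0$ such that (\ref{ass}) implies
\[
\un\nu[\sigma(0)=+1]=\ov\nu[\sigma(0)=-1]\leq\delta.
\]
In particular, the majority-vote process on $\Z^2$ has more than one invariant law for all sufficiently small $q>0$.
\end{theorem}

\subsection{Interfaces}

We construct the process from a Poisson set of points $(z,t,j,U)\in\Z^2\times\R\times\{\pm1\}\times[0,\varrho+1]$ of unit intensity. At such a point, the spin at $z$ flips to $j$ if it is $-j$ and $U<r(z,\sigma)$. This defines a stochastic flow of monotone maps $(\Xb_{s,t})_{s\leq t}$. We write $\un X_t$ and $\ov X_t$ for the trajectories started at time zero from all minus and all plus, and set
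\[
p(t):=\P[\un X_t(0)=+1].
\]
This function increases to $\un\nu[\sigma(0)=+1]$.

We use the diagonal coordinates $x=z_1-z_2$ and $y=z_1+z_2$, so the neighbours of $(x,y)$ are $(x\pm1,y\pm1)$. The sites with a given $x$ form a \emph{column}. For $f:\Z\to\R$, let $[f]$ be the configuration that is $+1$ precisely where $y<f(x)$, and let $X^f_t:=\Xb_{0,t}([f])$. The \emph{top} and \emph{bottom} of the interface of a trajectory $X$ are
\[
u_t(x):=\sup\{y:X_t(x,y)\neq\un X_t(x,y)\},\qquad
d_t(x):=\inf\{y:X_t(x,y)\neq\ov X_t(x,y)\}.
\]
Both are increasing in $X$. Spin flip combined with point reflection exchanges their roles, so every upper bound on $u$ comes with a lower bound on $d$.

\begin{theorem}[Relaxation and interface width]\label{T:relax}
Assume (\ref{ass}) with $\eps$ small enough. Then for all large $t$ one has $p(\infty)-p(t)\leq e^{-\log^2t}$, and the trajectory $X^f$ with $f=0$ satisfies
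\[
\P\big[u_t(0)>t^{1/4}\log^2t\ \text{ or }\ d_t(0)<-t^{1/4}\log^2t\big]\leq e^{-\log^2t}.
\]
\end{theorem}

\subsection{Good scales}

Both theorems follow from an induction on scales. We fix a sufficiently small absolute constant $\kappa>0$, then $\eta>0$ small in terms of $\kappa$, and then $\beta>0$ small in terms of $\eta$. We put $\alpha:=\frac12+\eta$, $\iota:=\eta/200$, and
\[
\|f\|_\alpha:=\sup_{x\neq x'}\frac{|f(x)-f(x')|}{|x-x'|^\alpha},\qquad
\Fi_L:=\{f:\|f\|_\alpha\leq L^{-\beta}\},
\]
\[
S_L:=L\log^6L,\qquad A_L:=L^{1/2+50\iota},\qquad\theta_L:=L^{1/2-4\iota}.
\]
Let $P^a_t:=e^{ta\Delta/2}$ be the heat semigroup on $\Z$. Let $U^f_L(x)$ be the top $u_{L^2}(x)$ of $X^f$, truncated to the interval $[f(x)-L,f(x)+L]$. Given constants $a_L,s_L>0$, define
\[
b_L(f):=\E[U^f_L(0)]-P^{a_L}_{L^2}f(0),\qquad
v_L(f):=L^{-2}\sum_{|x|\leq S_L}{\rm Cov}\big(U^f_L(0),U^f_L(x)\big).
\]
We call the scale $L$ \emph{good} if the following hold for all $f\in\Fi_L$ and all $f^-\leq f^+$ in $\Fi_L$.
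\begin{itemize}
\item[(B)] \emph{Bulk.} $p(2L)-p(L)\leq e^{-\log^{2.2}L}$.
\item[(C)] \emph{Concentration.} With probability at least $1-e^{-\log^{2.1}L}$, the top of $X^f$ satisfies $u_t(0)\leq P^{a_L}_tf(0)+\sqrt L\log^2L$ for all $t\leq L^2$.
\item[(M)] \emph{Moments.} $|b_L(f)|\leq L^{2/5}$ and $|v_L(f)-s_L|\leq L^{-1/20}$.
\item[(T)] \emph{Thin gaps close.} If $f^+-f^-\leq\vartheta\sqrt L$ on $|x|\leq L\log^5L$, then with probability at least $1-\vartheta\log^{10}L-L^{-10^{-5}}$, the trajectories $X^{f^+}$ and $X^{f^-}$ agree on $|x|\leq L$ for all $t\in[L^2,2L^2]$.
\item[(I)] \emph{Invasion.} Assume that $[f^-]\leq X_0\leq[f^+]$, that $f^+-f^-\leq A_L$ on $|x|\leq10S_L$, and that $f^+-f^-\leq\theta_L$ on $|x|\leq S_L$. Then with probability at least $1-e^{-\log^2L}$,
\[
u_{2L^2}(x)-d_{2L^2}(x')\leq\tfrac12\theta_L+L^{\alpha-1+10\iota}|x-x'|\qquad(|x|,|x'|\leq4S_L).
\]
\end{itemize}
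Property (I) says that a thin piece of interface invades a thick piece, whatever the latter contains. The constants at different scales will satisfy
\begin{equation}\label{chain}
|a_L-a_{L'}|+|s_L-s_{L'}|\leq L^{-1/25},\qquad\text{where }L':=L/\lceil L^\kappa\rceil.
\end{equation}

\begin{proposition}[Induction step]\label{P:step}
Assume (\ref{ass}) with $\eps\leq1$, and let $L$ be large in terms of $\varrho$ and $R_0$. Assume that $p(\sqrt L)\leq\frac14$, and that all scales in $[L^{10^{-5}},L^{1-\beta}]$ are good, with constants in $[\frac12,2]$ that satisfy (\ref{chain}) within this range. Then $L$ is good, with constants that satisfy (\ref{chain}).
\end{proposition}

\begin{proposition}[Initial scales]\label{P:base}
Let $L_0$ be large in terms of $\varrho$, and let $L_1<\infty$. If (\ref{ass}) holds with $\eps$ small enough in terms of $\varrho,R_0,L_1$, then each $L\in[L_0,L_1]$ is good with $a_L=s_L=1$.
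\end{proposition}

\subsection{Discussion and open problems}

Majority-vote processes are among the basic examples in Liggett's book \cite{Lig85}. The version (\ref{mv}) was simulated by de Oliveira \cite{Oli92}, who found a phase transition at $q\approx0.075$. On $\Z$, the nearest-neighbour process is ergodic for all $q>0$ by Gray's theorem \cite{Gra82}. Non-ergodicity of majority-vote processes is known on regular trees \cite{BG21,DH25} and on some other nonamenable graphs \cite{DeG25}. On $\Z^2$ the question has remained open, see \cite{BG21,Gac23}.

The two classical methods do not apply. For (\ref{mv}), the ratio of forward to backward rates is the same for flips that break two and four bonds, so the process is not a stochastic Ising model and there is no Gibbs measure for a Peierls argument. Toom's theorem \cite{Too80} and its extensions \cite{BG91,Gra99} need droplets that shrink at linear speed, while under (\ref{ass})~(ii) flat interfaces have no drift. Droplets shrink only through curvature. This effect is expected to be destroyed by an arbitrarily small bias, so a proof has to use the symmetry at every scale.

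Several of our tools come from earlier work. The relation between zero-temperature interfaces and the exclusion process is classical \cite{Spo93,LST14}. The step from erosion of droplets to stability of a phase follows the multiscale arguments of \cite{BG91,FSS02,GS26}. Absorbing a small perturbation into a diffusion constant, one scale at a time, is the strategy of \cite{BK91}. Lacoin \cite{Lac17} used fluctuations of the area between two exclusion interfaces to make them coalesce. We estimate the extinction of this area with the log-Laplace method for superprocesses, compare \cite{MP92}. In the appendix we use the entropy method of Holley and Stroock \cite{HS77}.

Our proof gives no useful lower bound on the critical noise. It does not cover $\Z^d$ with $d\geq3$, synchronous updates, or the variant in which a site keeps its opinion in case of a tie. We also do not know whether all invariant laws are mixtures of $\un\nu$ and $\ov\nu$.

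\subsubsection*{Outline}

Subsection~\ref{S:main} derives Theorems \ref{T:main} and \ref{T:relax} from the two propositions. Subsections \ref{S:restart} and \ref{S:local} draw consequences from the induction hypothesis. These are used in Subsections \ref{S:mom}--\ref{S:bulk} to prove the five parts of Proposition~\ref{P:step}. Proposition~\ref{P:base} is proved in the appendix.

\section{Proofs}

\subsection{The main theorems}\label{S:main}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:relax}]
We may assume $\delta\leq\frac14$. Choose $L_0$ large and $L_1:=L_0^{10^5}$. Then choose $\eps$ so small that Proposition~\ref{P:base} applies and $p(2L_0)\leq\delta/2$. Suppose that all scales in $[L_0,M]$ are good, with $M\geq L_1$, and that (\ref{chain}) holds in this range. Summing (B) over dyadic scales gives $p(M)\leq\delta$, and summing (\ref{chain}) shows that all constants lie in $[\frac12,2]$. By Proposition~\ref{P:step} we can replace $M$ by $M^{1/(1-\beta)}$. Hence all $L\geq L_0$ are good and $p(\infty)\leq\delta$. Theorem~\ref{T:relax} follows by summing (B) and by applying (C) with $L=\sqrt t$.
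\end{proof}

\subsection{Restarting the process}\label{S:restart}

For the rest of this section we work under the assumptions of Proposition~\ref{P:step}. Constants $c,C$ do not depend on $L$ or $\eps$. We write $A\lesssim B$ or $A=\tO(B)$ if $|A|\leq B\log^CL$. A quantity is \emph{negligible} if it is at most $e^{-c\log^2L}$. An event is \emph{likely} if its complement has negligible probability. An intersection of polynomially many likely events is likely. We put
\[
w:=L^{10^{-5}},\qquad W:=L^{1/100},\qquad m:=\lceil\log^{1/4}L\rceil.
\]

We translate initial interfaces so that they pass near the origin, and only consider times $t\leq3L^2$ and sites in the box $|x|,|y|\leq L^{10}-L^4t$. This box shrinks much faster than influence or heat can spread, so its exterior plays no role. Heights are truncated to the box, so complements of likely events contribute negligibly to moments. We ignore the rounding of auxiliary scales and times.

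\begin{lemma}[Restarting]\label{L:restart}
There is an event $\Gi$ with $\P[\Gi^{\rm c}]\leq e^{-c\log^{2.2}L}$ on which the following hold.
\begin{itemize}
\item[(a)] In a time interval of length $t$, influence travels a distance of at most $w(1+t)$.
\item[(b)] $\Xb_{s,t}(-1)=\un X_t$ and $\Xb_{s,t}(+1)=\ov X_t$ for $0\leq s\leq t-2w$.
\item[(c)] Each trajectory satisfies $d_t\leq u_t+w^3$.
\item[(d)] If $f^\pm$ are $1$-Lipschitz, $u_s\leq f^+-w^3$ and $d_s\geq f^-+w^3$, then $\sigma:=(X_s\vee[f^-])\wedge[f^+]$ satisfies $\Xb_{s,t}(\sigma)=X_t$ for all $t\geq s+2w$.
\end{itemize}
\end{lemma}

\begin{proof}
Counting chains of Poisson points shows that (a) fails with probability at most $e^{-cw}$. By (B) at scale $w$, we may assume that $\Xb_{(k-2)w,kw}(\pm1)=\Xb_{(k-1)w,kw}(\pm1)$ for all $k\geq2$. Induction and monotonicity give (b).

By (a) and (b), $\un X_t(z)$ and $\ov X_t(z)$ are determined by Poisson points within distance $3w^2$ of $z$. Since $p(2w)\leq\frac14$, they differ throughout a given unit time interval with probability at least $c$. So outside probability $e^{-cw}$, every vertical segment of length $w^3$ always contains a site where they differ. At sites with $u_t(x)<y<d_t(x)$ we have $\un X_t=X_t=\ov X_t$. This gives (c).

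In (d), we have $f^+-f^-\geq w^3$ by (c). It suffices to take $t=s+2w$. Near a site with $f^-+w^3/2<y<f^+-w^3/2$ we have $\sigma=X_s$, and (a) applies. Near a higher site we have $\sigma\leq X_s=\un X_s$, so both sides equal $\un X_t$ there by (a) and (b). Lower sites are treated symmetrically.
\end{proof}

We call $f$ \emph{admissible} if $\|f\|_\alpha\leq\gamma/2$, where $\gamma$ is an arbitrary fixed multiple of $L^{-\beta}$. Below, $\gamma$ is doubled a bounded number of times. Admissible functions lie in $\Fi_\ell$ for all $\ell\leq L^{1-\beta}$. The \emph{envelopes} and the \emph{thickness} of a trajectory are
\[
h^+_t(x):=w^3+\sup_{x'}\big(u_t(x')-\gamma|x-x'|^\alpha\big),\qquad
h^-_t(x):=-w^3+\inf_{x'}\big(d_t(x')+\gamma|x-x'|^\alpha\big),
\]
and $G_t:=h^+_t-h^-_t$. Note that $\|h^\pm_t\|_\alpha\leq\gamma$. To \emph{restart} at time $s$ means to apply Lemma~\ref{L:restart}~(d) with $f^\pm=h^\pm_s$, and then to apply the induction hypothesis to the Poisson points after time $s$. By (b) and (d), the restarted process has the same top and bottom as $X$ from time $s+2w$ on. Before that time, (a) suffices.

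We often use that $P^a_t$ does not increase $\|\cdot\|_\alpha$, and that
\begin{equation}\label{heat}
|\nabla^kP^a_tf|\leq C\|f\|_\alpha\,t^{(\alpha-k)/2}\qquad(1\leq k\leq4).
\end{equation}

\begin{lemma}[Regularity]\label{L:reg}
For admissible $f$, it is likely that $X^f$ satisfies $G_t\leq W$ for all $t$, and that
\begin{equation}\label{smooth}
u_t(x)-d_t(x')\leq W+\tfrac\gamma4|x-x'|^\alpha\qquad(t\geq L,\ |x-x'|\leq\sqrt t/\log L).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell:=L^{1/1000}$ and $\delta:=|x-x'|$. We show by induction over the multiples $t$ of $2\ell^2$ that
\[
u_t(x)-d_t(x')\leq\tfrac12\theta_\ell+\gamma\delta^\alpha\qquad\text{for all }x,x'.
\]
This implies $G_t\leq\theta_\ell$.

If $\delta\leq\ell^{1-\eta/2}$, we restart at time $t-2\ell^2$. Then (I) gives the bound $\frac12\theta_\ell+\ell^{-\eta/10}\delta^\alpha$, and $\ell^{-\eta/10}\leq\gamma/4$.

For larger $\delta$, let $\mu^2$ be the least multiple of $2\ell^2$ above $\delta^2\log L$. Over a time of at most $\mu^2$, the top exceeds the heat flow by at most $\sqrt\mu L^{3\beta}$. This is (C) if $\mu\leq L^{1-\beta}$. Otherwise it follows by applying (C) at scale $L^{1-\beta}$ at most $3L^{2\beta}$ times. If $t\geq\mu^2$, restarting at $t-\mu^2$ and using (\ref{heat}) gives
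\[
u_t(x)-d_t(x')\leq\theta_\ell+2\sqrt\mu L^{3\beta}+C\gamma\delta\mu^{\alpha-1}\leq\tfrac\gamma4\delta^\alpha.
\]
If $t<\mu^2$, we start from time zero and get $2\sqrt\mu L^{3\beta}+\frac\gamma2\delta^\alpha\leq\gamma\delta^\alpha$. This completes the induction. Since $w\ell^2\ll W$, Lemma~\ref{L:restart}~(a) gives both claims at intermediate times.
\end{proof}

Let $\tau_xf:=f(x+\cdot)-(x\bmod2)$, which corresponds to a translation of the lattice.

\begin{lemma}[Decomposition]\label{L:dec}
Let $f$ be admissible, $\ell\in[L^{1/5},L^{1-\beta}]$, $P:=P^{a_\ell}_{\ell^2}$, and let $h_n:=h^+_{n\ell^2}$ be the envelope of $X^f$. Then
\begin{equation}\label{dec}
h_{n+1}=Ph_n+b_n+\xi_{n+1}+e_{n+1},\qquad b_n(x):=b_\ell(\tau_xh_n).
\end{equation}
Here $\xi_{n+1}$ is $U^{h_n}_\ell$, computed from the Poisson points after time $n\ell^2$, minus its conditional mean. There are variables $\bar e_{n+1}\geq0$ with conditional mean at most $4W$ such that likely $|e_{n+1}|\leq\bar e_{n+1}\lesssim\sqrt\ell$ and $\xi_{n+1}\lesssim\sqrt\ell$. In particular,
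\begin{equation}\label{mean}
|\E h_n-P^nf|\leq2n\ell^{2/5}\qquad(n\geq1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\bar e_{n+1}:=2W+U^{h_n}_\ell-U^{h_n-W}_\ell$. By Lemmas \ref{L:restart} and \ref{L:reg}, the top at time $(n+1)\ell^2$ likely lies between $U^{h_n-W}_\ell$ and $U^{h_n}_\ell$, and within $2W$ of $h_{n+1}$. The bound on the conditional mean follows from monotonicity and invariance under even vertical shifts. The remaining bounds follow from (C) and (M).
\end{proof}

\subsection{Locality}\label{S:local}

In this subsection we show that influence spreads only diffusively along a thin interface. Throughout, $\ell\in[L^{0.9},L^{1-\beta}]$ and $R:=\ell\log^5L$.

\begin{lemma}[Diffusive locality]\label{L:loc}
Let $X,X'$ start from $[f],[f']$ with $f,f'$ admissible, and let them use the same Poisson points in the strip $|x|\leq2R$.
\begin{itemize}
\item[(i)] Suppose they also use the same points everywhere after a given time $s$. Then it is likely that if they agree on $|x|\leq R$ at time $s$, they agree on $|x|\leq R/2$ during $[s,s+3\ell^2]$.
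\item[(ii)] Suppose that $f=f'$ on $|x|\leq2R$, and that the points outside the strip are independent. Then it is likely that $X,X'$ and their tops agree on $|x|\leq R/2$ up to time $3\ell^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We first construct a \emph{screen}. Let $f^-\leq f^+$ be admissible with $f^+-f^-\leq CW$ on $|x|\leq\ell\log^2L$. We claim that with probability at least $0.9$, $X^{f^+}$ and $X^{f^-}$ agree on $|x|\leq2R_0$ throughout $[\sqrt\ell,3\ell^2]$.

Fix a dyadic $T\in[\sqrt\ell/2,3\ell^2]$, put $\mu:=T^{1/2-10^{-7}}$, and let $t\leq2T$ be a multiple of $\mu^2$. Let $g$ be the upper envelope of $X^{f^+}_t$ minus the lower envelope of $X^{f^-}_t$. By (\ref{mean}) at scale $\mu$, we have $\E g\leq\mu^{0.41}$ on $|x|\leq\ell$. If $g>\mu^{0.49}$ somewhere in $|x|\leq\mu\log^5\mu$, then by H\"older continuity $g\geq\mu^{0.49}/2$ on an interval of length $\mu^{0.97}$. By Markov's inequality this has probability $\tO(\mu^{-0.05})$. By (T), the probability of a disagreement on $|x|\leq\mu$ during $[t+\mu^2,t+2\mu^2]$ is therefore at most $2\mu^{-10^{-5}}$. Summing over $t$ and $T$ proves the claim.

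For (i), suppose that at a stopping time $X$ and $X'$ agree on $|x|\leq R'$, with $R/2\leq R'\leq R$, and both have thickness at most $W$. Then their envelopes differ by $O(W)$ on this strip. We restart both, let $f^+$ be the maximum of their upper envelopes and $f^-$ the minimum of their lower ones, and place screens at $\pm(R'-\ell\log^2L)$. With conditional probability at least $0.8$ both screens hold. On $\Gi$, no disagreement reaches the screens within time $\sqrt\ell$, so none ever passes them.

If a disagreement does pass, we repeat the argument at the next integer time, with $R'$ reduced by $2\ell\log^2L$. The probability of $\log^2L$ successive failures is negligible, and by Lemma~\ref{L:reg} the thickness is likely at most $W$ at all times. This proves (i).

For (ii), we first change $f$ to $f'$ and apply (i) with $s=0$. We then resample the points outside the strip, for one site and one unit time interval at a time. Each time we apply (i) at the end of that interval. Only polynomially many steps are needed. The tops agree because $\un X$ is local, by Lemma~\ref{L:restart}~(a) and (b).
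\end{proof}

\begin{lemma}[Covariances]\label{L:cov}
Let $f,f'$ be admissible, and let $\xi,\xi'$ be the centred versions of $U^f_\ell,U^{f'}_\ell$. Then $\E[\xi(x)\xi'(x')]\lesssim\ell$. This covariance is negligible if $|x-x'|>4R$. It is also negligible if $f'-f\geq\sqrt\ell\log^3L$ within distance $2R$ of $x'$. Moreover,
\begin{equation}\label{cov}
\begin{split}
\E[\li\phi,\xi\re\li\phi',\xi\re]={}&s_\ell\ell^2\li\phi,\phi'\re\\
&+\tO\Big(\ell^2\|\phi\|_2\big(\ell^{-1/20}\|\phi'\|_2+\max_{|k|\leq4R}\|\phi'(\cdot+k)-\phi'\|_2\big)\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from (C). By Lemma~\ref{L:loc}~(ii), tops at distance more than $4R$ likely coincide with independent variables, which gives the second. For (\ref{cov}), replace $\phi'(x')$ by $\phi'(x)$ in the double sum and use the bound on $v_\ell$ in (M).

For the third claim, Lemma~\ref{L:loc} allows us to assume that $f'\geq f+\sqrt\ell\log^3L$ everywhere. Resample the Poisson points above the curve $P^{a_\ell}_tf+\frac12\sqrt\ell\log^3L$. By (C), both before and after resampling, $X^f$ likely equals $\un X$ above $P^{a_\ell}_tf+\sqrt\ell\log^2\ell$. Since $\un X$ is local, $X^f$ is unchanged on a wide band between these curves. It is therefore unchanged below the band, and so is its top. In the same way, the top of $X^{f'}$ is likely unchanged if we resample the points below the first curve. So again the two tops likely coincide with independent variables.
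\end{proof}

\subsection{Moments and concentration}\label{S:mom}

In this subsection we prove (M) and (C) at scale $L$. We take $\ell:=L'$ from (\ref{chain}), put $N:=L^2/\ell^2$ and $R:=\ell\log^7L$, and use the notation of Lemma~\ref{L:dec}. Let $\Psi$ be one of the functionals
\[
\ell^{-2/5}b_\ell\qquad\text{and}\qquad\ell^{1/20}(v_\ell-s_\ell),
\]
so that $|\Psi|\leq1$. Let $Z_n$ be the value at time $n\ell^2$ of the Gaussian process on $\Z$ that starts from zero and solves $dZ=\frac12a_\ell\Delta Z\,dt+\sqrt{s_\ell}\,dB$, with independent Brownian motions $B(x)$. We call a functional \emph{odd} if it changes sign under $f\mapsto-f(-\,\cdot)$.

\begin{lemma}[Gaussian replacement]\label{L:gauss}
There are an absolute constant $c_1>0$ and a functional $\Phi$ with $|\Phi|\leq1$, depending only on the increments of a function on $[-2R,2R]$, such that
\[
\big|\E\Psi(\tau_xh_{n+1})-\E\Phi(\tau_xP^nf+Z_n)\big|\leq L^{-c_1}\qquad(f\in\Fi_L,\ 1\leq n\leq N).
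\]
If $\Psi=\ell^{-2/5}b_\ell$, then $\Phi$ is odd.
\end{lemma}

\begin{proof}
\emph{Step 1: continuity of $\Psi$.} If $f,f'$ are admissible and $f-f'$ has oscillation $O(W)$ on $[-R,R]$, then $|\Psi(f)-\Psi(f')|\leq L^{-1/4}$. Indeed, by Lemma~\ref{L:loc} and a vertical shift we may assume $|f-f'|\leq CW$ everywhere. Monotonicity then gives $\E|U^f_\ell-U^{f'}_\ell|\leq CW$, so means change by $O(W)$ and covariances by $\tO(W\sqrt\ell)$. Since top and bottom likely differ by at most $W$, assumption (\ref{ass})~(ii) shows that $\ell^{-2/5}b_\ell$ is odd up to an error $L^{-1/4}$.

\emph{Step 2: construction of $\Phi$.} For admissible $f$, let $\bar\Psi(f):=\E\Psi(h^+_{\ell^2})$, computed for $X^f$. Let ${\rm osc}$ denote the oscillation on $[-2R,2R]$. After a vertical shift, we apply (T) to $f\wedge f'$ and $f\vee f'$ on $O(\log^7L)$ blocks that cover $[-R,R]$. With Step~1, this gives
\[
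|\bar\Psi(f)-\bar\Psi(f')|\leq\big(\ell^{-1/2}{\rm osc}(f-f')+\ell^{-10^{-5}}\big)\log^{18}L.
\]
Define $\Phi(g):=\inf_f[\bar\Psi(f)+\ell^{-1/2}{\rm osc}(g-f)\log^{18}L]$, truncated to $[-1,1]$. In the case of $b_\ell$, replace $\Phi$ by its odd part. Then $\Phi$ is $\tO(\ell^{-1/2})$-Lipschitz in the supremum norm, and it is within $\tO(\ell^{-10^{-5}})$ of $\bar\Psi$ on admissible functions. Applying (T) to $h_n$ and $h_n-W$, we also get
\[
\E\Psi(\tau_xh_{n+1})=\E\Phi(\tau_xh_n)+\tO(\ell^{-10^{-5}}).
\]

\emph{Step 3: central limit theorem.} We may take $x=0$. Let $D:=L^{c_2}$ for a small absolute constant $c_2$. Let $\phi_i$ be heat kernels of width $R/D$, centred on a grid of mesh $R/D$ in $[-2R,2R]$. Replacing $h_n$ by the linear interpolation of the values $\li\phi_i,h_n\re$ changes $\Phi$ by $\tO(L^\eta D^{-1/2})$. The same holds in expectation for $P^nf+Z_n$. After mollifying, it suffices to consider a function of the $O(D)$ variables $\ell^{-1/2}\li\phi_i,\cdot\re$ whose first three derivatives are at most $D^C$, with $C$ absolute.

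Iterating $L\mapsto L'$ leads to a scale $\mu\in[L^{0.98},L^{0.99}]$. Put $t:=n\ell^2$ and
\[
Y_k:=\big(\ell^{-1/2}\li P^{a_\mu}_{t-k\mu^2}\phi_i,h^+_{k\mu^2}\re\big)_i\qquad(k\mu^2\leq t).
\]
By Lemma~\ref{L:dec} at scale $\mu$, each coordinate is a martingale plus an error of total expected size at most $C(L/\mu)^2\mu^{2/5}\ell^{-1/2}\leq L^{-1/20}$. The martingale increments are likely $\tO(\sqrt{\mu/\ell})$. By (\ref{cov}), their conditional covariances equal those of the corresponding Gaussian increments with constants $a_\mu,s_\mu$, up to a relative error $\tO(\mu^{-1/20}+D\mu/\ell)$. The total variance of each coordinate is $\tO(L/\ell)$.

We now replace the increments by Gaussian ones, starting with the last, and expand to third order as in Lindeberg's method. The total error is $\tO(D^CL^{\kappa-1/250})$. Finally, by (\ref{chain}), changing $a_\mu,s_\mu$ to $a_\ell,s_\ell$ changes $P^nf+Z_n$ on $[-2R,2R]$ by $\tO(L^{\alpha-1/26})$ in expected supremum norm. Choosing $c_2$ small, and then $\kappa$ and $\eta$, completes the proof.
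\end{proof}

\begin{proof}[Proof of (M)]
We may assume $3\kappa<c_1$. Put $\Phi_n(\phi):=\E\Phi(\phi+Z_n)$ and $|\phi|_*:=\sqrt\ell\max_{|x|\leq2R}|\nabla\phi(x)|$. Fourier transformation shows that the squared Cameron--Martin norm for $Z_n$, $n\geq1$, is at most $C(\|\nabla\phi\|_2^2+\ell^{-2}\|\phi\|_2^2)$. The restriction of $\phi-\phi(0)$ to $[-2R,2R]$ thus has an extension of Cameron--Martin norm $\tO(|\phi|_*)$. Since $|\Phi|\leq1$, the derivatives of $\Phi_n$ at any point satisfy
\begin{equation}\label{CM}
\Phi_n'[\phi]\lesssim|\phi|_*,\qquad\Phi_n''[\phi,\phi']\lesssim|\phi|_*|\phi'|_*.
\end{equation}
In law, $Z_N$ is $Z_n$ plus an independent field whose gradient has variance at most $C/(\ell\sqrt n)$. With $Q(k):=k^2/2$, so that $|Q|_*\lesssim\ell^{3/2}$, it follows that
\begin{equation}\label{stat}
\Phi_n(0)-\Phi_N(0)\lesssim n^{-1/4},\qquad\Phi_n'(0)[Q]-\Phi_N'(0)[Q]\lesssim n^{-1/4}\ell^{3/2}.
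\end{equation}
Let $\phi:=\tau_xP^nf$. We write $\phi$ as an affine function, plus $\Delta\phi(0)Q$, plus a remainder. By (\ref{heat}), these three parts have seminorms $\tO(L^\eta n^{-1/4})$, $\tO(L^\eta n^{-3/4})$ and $\tO(L^\eta n^{-5/4})$.

First let $\Psi=\ell^{-2/5}b_\ell$. Since $\Phi$ is odd, $\Phi_n$ vanishes on all affine functions. This is the essential use of the symmetry. By (\ref{CM}) and (\ref{stat}),
\[
\Phi_n(\phi)=\Delta\phi(0)\,\Phi_N'(0)[Q]+\tO(L^{2\eta}/n).
\]
Set $a':=2\ell^{2/5-2}\Phi'_N(0)[Q]$, so that $a'\lesssim\ell^{-1/10}$, and $a_L:=a_\ell+a'$. Lemma~\ref{L:gauss} gives
\[
\E b_{n+1}=\tfrac12a'\ell^2\Delta P^nf+\tO(\ell^{2/5}L^{2\eta}/n).
\]
Summing (\ref{dec}), and bounding $b_0$ and $b_1$ by $\ell^{2/5}$, we obtain
\[
\E h_N=P^Nf+\tfrac12(N-2)a'\ell^2\Delta P^{N-2}f+\tO(\ell^{2/5}L^{2\eta}).
\]
By (\ref{heat}), the first two terms equal $P^{a_L}_{L^2}f+O((a'^2+|a'|/N)L^\alpha)$. Likely $|U^f_L-h_N|\leq2W$. Since $\eta\ll\kappa$, we conclude that $|b_L(f)|\leq L^{2/5}$.

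Now let $\Psi=\ell^{1/20}(v_\ell-s_\ell)$ and $M:=\sum_{n=1}^NP^{N-n}\xi_n$. By (\ref{dec}), $U^f_L-P^Nf$ and $M$ differ by $O(N\ell^{2/5})$ in mean absolute value, and both are likely $\tO(N\sqrt\ell)$. Orthogonality of martingale increments therefore gives
\[
v_L(f)=\frac1N\sum_{n=1}^N\sum_xP^{N-n}(0,x)\,\E v_\ell(\tau_xh_{n-1})+\tO(N^2L^{-1/10}).
\]
By (\ref{CM}) and (\ref{stat}), $\Phi_n(\phi)=\Phi_N(0)+\tO(L^\eta n^{-1/4})$. With $s_L:=s_\ell+\ell^{-1/20}\Phi_N(0)$, Lemma~\ref{L:gauss} yields
\[
v_L(f)-s_L\lesssim\ell^{-1/20}L^\eta N^{-1/4}+N^2L^{-1/10}.
\]
This is smaller than $L^{-1/20}$ by a power of $L$. The definitions of $a_L$ and $s_L$ imply (\ref{chain}).
\end{proof}

For the next proof we recall Freedman's inequality \cite{Fre75}. A martingale started from zero, with jumps at most $K$ and predictable quadratic variation at most $V$, exceeds $A$ with probability at most $\exp(-A^2/(2V+2KA))$.

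\begin{proof}[Proof of (C)]
We prove (C) for all $t\leq3L^2$. By (\ref{cov}), the conditional variance of $P^k\xi_n(x)$ is at most $C\ell(k+1)^{-1/2}+\tO(\ell/(k+1))$. These bounds sum to at most $CL$. We apply Freedman's inequality, after truncation, to $\sum_kP^{n-k}\xi_k(x)$ and to the martingale part of $\sum_kP^{n-k}\bar e_k(x)$. The remaining terms in (\ref{dec}), and the change from $a_\ell$ to $a_L$, contribute less than $\sqrt L$. Between multiples of $\ell^2$ we use (C) at scale $\ell$. So it is likely that
\[
u_t\leq P^{a_L}_tf+A\quad\text{for all }t,\qquad\text{where }A:=\sqrt L\log^{3/2}L.
\]
To improve the probability, let $s$ be the first integer time after this bound fails. On $\Gi$ we still have $u_s\leq P^{a_L}_sf+A+w^3$. By Lemma~\ref{L:restart}~(d), we can repeat the argument from the function $P^{a_L}_sf+A+2w^3$. The probability of $m$ successive failures is at most $e^{-cm\log^2L}$, and $m(A+2w^3)\leq\sqrt L\log^2L$. Adding $\P[\Gi^{\rm c}]$ gives (C).
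\end{proof}

\subsection{Closing of thin gaps}\label{S:gap}

In this subsection we prove (T) at scale $L$. Where two interfaces are apart they fluctuate independently, so the area between them dies out like a critical branching process.

\begin{proof}[Proof of (T)]
We may assume $\vartheta\leq1$. Put $\ell:=L^{0.99}$, $N:=L^2/(2\ell^2)$ and $K:=L^{10^{-4}}$. We apply Lemma~\ref{L:dec} to $X^{f^-}$ and, with primes, to $X^{f^+}$. Let $g_n:=h'_n-h_n\geq0$. By (C) at scale $L$, likely $g_n\leq\Gamma:=5\sqrt L\log^2L$ on $|x|\leq L\log^4L$. Outside this interval the weights below are negligible.

Define $\psi_n:=L^{-3/2}\chi_n$ by
\[
\chi_N(x):=Ke^{-|x|/L},\qquad
\frac1{\chi_n}:=\Big(1+\frac{C_0}N\Big)^{-1}\Big(\frac1{\chi_{n+1}}+\frac1{100N\log^2L}\Big).
\]
Each $1/\chi_n$ is a nonnegative combination of $1$ and $e^{|x|/L}$. Hence $\Delta\chi_n\leq CL^{-2}\chi_n$, and $P\chi_n\leq(1+C_0/N)\chi_n$ if $C_0$ is large. It follows that
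\begin{equation}\label{loglap}
P\psi_{n+1}-\frac{\ell^2}{5\Gamma}\psi_{n+1}^2\leq\psi_n,\qquad
\chi_0\leq C\min(\log^2L,Ke^{-|x|/L}).
\end{equation}

Let $D:=\li\psi_{n+1},\xi'_{n+1}-\xi_{n+1}\re$, and let $V$ be its conditional variance. Likely $|D|=o(1)$. Cut $\Z$ into blocks of length $L^{0.995}$. Call a block \emph{open} if $g_n\geq\sqrt\ell\log^3L$ on it and on its two neighbours. On all other blocks, $g_n\leq L^{0.498}$ by H\"older continuity.

By Lemma~\ref{L:cov}, up to a total error $\tO(K^2L^{-1/400}/N)$, the variance $V$ is the sum of the variances of the blocks, and each open block contributes $2s_\ell\ell^2\sum\psi_{n+1}^2$. The indicator of the open blocks is at least $(g_n-L^{0.498})/\Gamma$. Therefore
\[
V\geq\frac{\ell^2}\Gamma\li\psi_{n+1}^2,g_n\re-\frac{L^{-1/1000}}N.
\]
After a negligible truncation, the conditional mean of $e^{-D}$ is at least $e^{V/5}$. The other error terms in (\ref{dec}) contribute $O(K\ell^{2/5}L^{-1/2})$ per step in expectation. So (\ref{loglap}) gives
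\[
\E e^{-\li\psi_{n+1},g_{n+1}\re}\geq\E e^{-\li\psi_n,g_n\re}-2L^{-1/1000}/N.
\]
Summing over $n$, we see that the event $E:=\{\li\psi_N,g_N\re\leq1\}$ fails with probability at most $C\vartheta\log^3L+CL^{-1/1000}$.

It remains to pass from a small gap to exact agreement. By (\ref{dec}), $\E[1_E\li\psi_N,g_n\re]\leq C$ for $N\leq n\leq4N$. If $g_n>\sqrt LK^{-1/10}$ somewhere in $|x|\leq2L$, then H\"older continuity gives $\li\psi_N,g_n\re\geq cK^{0.7}L^{-2\eta}$. Put $\mu:=LK^{-1/10}$. By Markov's inequality, outside a further event of probability $2K^{-0.4}$, the gap is at most $K^{-1/20}\sqrt\mu$ on $|x|\leq2L$ at all multiples $t$ of $\mu^2$ in $[L^2/2,2L^2]$.

Now consider a disagreement in a block of radius $\mu$ during $[t+\mu^2,t+2\mu^2]$. It requires a failure of (T) at scale $\mu$ for the processes restarted at time $t$, which has conditional probability at most $L^{-c}$. By Lemma~\ref{L:loc}~(i), it likely also requires a disagreement at time $t$ within distance $\mu\log^5L$. Tracing back $\log^2L$ steps gives that many failures in disjoint time intervals. Summed over all such chains, the probability is at most $L^C(CL^{-c}\log^5L)^{\log^2L}$, which is negligible. Adding the error probabilities gives (T).
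\end{proof}

\subsection{Invasion}\label{S:inv}

In this subsection we prove (I) at scale $L$. The thin part of the interface acts as an absorbing boundary for the thickness. This makes the thickness near that boundary small enough for (I) to apply at a smaller scale.

\begin{proof}[Proof of (I)]
Put $\ell:=L^{1-10\iota}$, $\lambda:=L^{1-6\iota}$, $S:=S_L$ and $\gamma:=2L^{-\beta}$. By (C), outside an event of probability $e^{-c\log^{2.1}L}$ we have $\Gi$, the bounds
\begin{equation}\label{band}
u_t\leq P^{a_L}_tf^++\sqrt L\log^2L,\qquad d_t\geq P^{a_L}_tf^--\sqrt L\log^2L,
\end{equation}
and, for all integers $s\geq0$ and $\mu\in[\ell,\lambda]$,
\begin{equation}\label{sub}
G_t\leq P^{a_\mu}_{t-s}G_s+\sqrt\mu\log^3L\qquad(s\leq t\leq s+\mu^2).
\end{equation}
We work on this event.

\emph{Step 1: creation and growth of clean intervals.} Call a point $x$ with $|x|\leq8S$ \emph{clean} at time $t$ if $G_t(x)\leq\theta_\ell$. For this it suffices that
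\begin{equation}\label{clean}
u_t(x')-d_t(x'')\leq\tfrac12\theta_\ell+\gamma|x'-x''|^\alpha\quad\text{for all }x',x''\text{ within distance }\ell^{1-\eta/2}\text{ of }x.
\end{equation}
Indeed, by (\ref{band}), all pairs satisfy $u_t(x')-d_t(x'')\leq2A_L+\frac\gamma2(|x-x'|^\alpha+|x-x''|^\alpha)$. Since $\gamma\ell^{\alpha(1-\eta/2)}\gg A_L$, the more distant pairs contribute at most $2w^3$ to $G_t(x)$. This gives two facts.
\begin{itemize}
\item[(1)] Suppose an interval of radius $S_\ell$ is clean at time $t$, and $G_t\leq A_\ell$ within distance $10S_\ell$ of its centre. Then likely the concentric interval of radius $3S_\ell$ is clean at time $t+2\ell^2$.
\item[(2)] Suppose $\mu\in[\ell L^\iota,\lambda]$ and $G_t\leq\sqrt\mu/\log^{11}L$ on an interval of length $\mu\log^9L$. Then likely it contains a clean interval of length $\mu$ at time $t+\mu^2$.
\end{itemize}
Fact (1) follows from (I) at scale $\ell$ and (\ref{clean}). For (2), restart at time $t$ and consider $\frac12\log^3L$ blocks of radius $\mu$ at mutual distance $\mu\log^6L$. By (T), on each block the trajectories from $[h^+_t]$ and $[h^-_t]$ agree after time $\mu^2$ with probability at least $\frac12$. By Lemma~\ref{L:loc}~(ii), these events likely coincide with independent ones, so likely one of them occurs. On that block $X$ equals the trajectory from $[h^+_t]$. For the latter, (\ref{smooth}) with $2\gamma$ in place of $\gamma$ gives (\ref{clean}). In both facts, the probability of failure is negligible also conditionally on the past.

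\emph{Step 2: a barrier.} Let $J_t$ be the interval $|x|\leq\frac12S+\frac52St/L^2$, and let $J^\rho_t$ be its $\rho$-neighbourhood. We claim that
\begin{equation}\label{barrier}
G_s\leq\sqrt\lambda\text{ on }J_s\text{ for all multiples }s\leq t\text{ of }\lambda^2
\quad\Longrightarrow\quad G_t\leq A_\ell\text{ on }J^{2\lambda}_t.
\end{equation}
To see this, run the random walk with semigroup $P^{a_\lambda}$ backwards in time from $(x,t)$. Stop it when it lies in $J_s$ at a multiple $s$ of $\lambda^2$. Iterating (\ref{sub}) bounds $G_t(x)$ by $\tO(L^2\lambda^{-3/2})=\tO(L^{1/2+9\iota})$, plus the expectation of $G_0$ at the end point of the walk on the event that it is never stopped.

If $t\leq L^2/10$, the walk likely stays in $[-S,S]$, so this expectation is at most $2\theta_L$. For larger $t$, note that the walk starts within $2\lambda$ of a boundary that recedes at speed $\tO(1/L)$. By the gambler's ruin estimate, it is never stopped with probability $\tO(\lambda/L)$. The expectation is then $\tO(A_L\lambda/L)=\tO(L^{1/2+44\iota})$. Since $A_\ell=L^{1/2+45\iota-500\iota^2}$, this proves (\ref{barrier}).

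\emph{Step 3: rounds.} A round with parameter $\mu$ starts at a time $t$ at which
\[
G_t\leq\sqrt\mu/\log^{11}L\quad\text{on }J^{\lambda-\mu}_t.
\]
The first round starts at time zero with $\mu=\theta_L^2\log^{23}L$. A round begins with a \emph{recovery phase} of length $2\mu^2$. In its first half, (2) creates clean intervals at spacing $O(\mu\log^9L)$. In its second half, (1) makes them grow until they cover $J^\lambda_t$. There is enough time for this since $\mu\geq\ell L^\iota$. In the following \emph{maintenance phase}, (1) keeps $J^\lambda_t$ clean at time steps of $2\ell^2$.

The round ends when an application of (1) or (2) fails. By (\ref{sub}), we can then start a new round. Its parameter is $\mu\log^{30}L$ if the failure occurred in the recovery phase, and $\ell L^\iota$ if it occurred in the maintenance phase.

As long as there have been at most $m$ failures, $\mu\leq L^{1-8\iota+o(1)}$. Then (\ref{sub}) gives $G_t\lesssim\sqrt\mu$, and hence $G_t\leq\sqrt\lambda$, on $J_t$. So by induction on time, (\ref{barrier}) supplies the bound $G_t\leq A_\ell$ needed in (1). The probability of more than $m$ failures is at most $e^{-cm\log^2L}$.

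With at most $m$ failures, the recovery phases last $o(L^2)$ in total, so a maintenance phase begins before time $L^2$. From then on $G_t\leq L^{1/2-4.5\iota+o(1)}$ on $J_t$. We finally restart at time $2L^2-\ell^2$. By (C) at scale $\ell$ and (\ref{heat}),
\[
u_{2L^2}(x)-d_{2L^2}(x')\leq\tfrac12\theta_L+C\gamma\ell^{\alpha-1}|x-x'|\qquad(|x|,|x'|\leq4S).
\]
Since $\ell^{\alpha-1}\leq L^{\alpha-1+5\iota}$, this proves (I).
\end{proof}

\subsection{The bulk}\label{S:bulk}

In this subsection we prove (B) at scale $L$, which completes the proof of Proposition~\ref{P:step}. Let $Q(\rho)$ be the rectangle $|x|\leq\rho$, $|y|\leq\rho^{\alpha-\beta}$.

\begin{lemma}[Erosion of droplets]\label{L:erode}
There is a constant $K$ such that for $\rho\in[L^{1/10},L^{1/5}]$ the following is likely. The trajectory started from $+1$ on $Q(\rho)$ and $-1$ elsewhere differs from $\un X$ only inside $Q(K\rho)$, and equals $\un X$ at time $K^2\rho^2$.
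\end{lemma}

\begin{proof}
The initial state lies below $[f]$, where $f(x):=3\rho^{\alpha-\beta}-(K\rho)^{-\beta}|x|^\alpha$ belongs to $\Fi_{K\rho}$. It also lies below the point reflection of $[f]$. Applying (C) to both, we see that up to time $K^2\rho^2$ all differences from $\un X$ likely lie in the set
\[
|y|\leq4\rho^{\alpha-\beta}-c(K\rho)^{-\beta}(|x|+\sqrt t)^\alpha.
\]
For large $K$, this set is contained in $Q(K\rho)$ and is empty at time $K^2\rho^2$.
\end{proof}

\begin{proof}[Proof of (B)]
We assume only part (a) of Lemma~\ref{L:restart}, which fails with probability at most $e^{-cw}$. For $k\geq1$ and $kw\leq t<(k+1)w$, let $Y_t:=\Xb_{(k-1)w,t}(-1)$. Let $D_t$ be the set where $Y_t\neq\un X_t$, so that $D_w=\emptyset$. The process $Y$ follows the flow except at \emph{sources}, which are pairs $(z,kw)$ with
\[
\Xb_{(k-2)w,kw}(-1)(z)\neq\Xb_{(k-1)w,kw}(-1)(z).
\]
By (B) at scale $w$, a given pair is a source with negligible probability. Whether it is a source is determined by Poisson points within distance $3w^2$ and time $2w$. So outside probability $e^{-cm\log^2L}$, all sources are covered by $3m$ squares of side $Cw^2$, each at a single time.

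While $D_t\neq\emptyset$ we proceed in rounds. A round starts at a multiple $s$ of $w$, with $D_s$ covered by translates of $Q(\rho/2)$. Initially $\rho=L^{1/10}$. As long as two of the corresponding translates of $Q(2K\rho)$ meet, we merge these two and multiply $\rho$ by a constant. Let $Z$ be the trajectory started at time $s$ from $+1$ on the resulting translates of $Q(\rho)$ and $-1$ elsewhere.

If there is no source at time $s+w$, then $\un X_{s+w}\leq Z_{s+w}$. Indeed, near $D_s$ we have $Z_{s+w}=\Xb_{s,s+w}(+1)$, and elsewhere $\un X_{s+w}=\Xb_{s,s+w}(-1)$. From then until the next source, $\Xb_{s,t}(-1)=Y_t\leq\un X_t\leq Z_t$. While the droplets of $Z$ stay in their translates of $Q(K\rho)$, they do not interact. So if no source appears and the event of Lemma~\ref{L:erode} holds for each droplet, $D_t$ is empty at time $s+K^2\rho^2$.

Otherwise we end the round at the first multiple of $w$ by which a source has appeared or one of these events has failed. At that time $D_t$ is covered by the translates of $Q(2K\rho)$ and the new squares, and we start the next round with $4K\rho$ in place of $\rho$.

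Outside probability $e^{-cm\log^2L}$, at most $m$ rounds end by a failure of Lemma~\ref{L:erode}. At most $3m$ rounds end by a source, and there are at most $3m$ merges. Hence $\rho\leq C^mL^{1/10}\leq L^{1/5}$ throughout, and $D_t$ is nonempty for a total time of $o(L)$. So $D_t=\emptyset$ for some $t\in[L+2w,2L]$. At this time $\un X_t=Y_t\leq\Xb_{L,t}(-1)\leq\un X_t$. Therefore
\[
p(2L)-p(L)=\P\big[\un X_{2L}(0)\neq\Xb_{L,2L}(-1)(0)\big]\leq e^{-cw}+2e^{-cm\log^2L}\leq e^{-\log^{2.2}L}.\qedhere
\]
\end{proof}

\appendix

\section{Appendix}

We now prove Proposition~\ref{P:base}. Until the last proof, the rates are $r_0$ and $L$ is large. We show that $L$ is good with $a_L=s_L=1$, even if the bounds in (M) and all error probabilities are halved. We write $P_t:=P^1_t$.

\subsection{Staircases}

A \emph{staircase} is a configuration $[h]$ where $x+h(x)$ is odd and $|h(x+1)-h(x)|=1$ for all $x$. For $f\in\Fi_L$, $[f]$ is a staircase with $|h-f|\leq1$. The dynamics preserves staircases: each local extremum of $h$ flips at rate $\frac12$. So the increments $\zeta_t(x):=h_t(x+1)-h_t(x)$ form a symmetric simple exclusion process, and
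\begin{equation}\label{ssep}
dh_t=\tfrac12\Delta h_t\,dt+dM_t,\qquad d\li M(x)\re_t=\big(1-\zeta_t(x-1)\zeta_t(x)\big)dt,
\end{equation}
with orthogonal martingales $M(x)$. By Freedman's inequality, for any initial staircase and any $x$,
\begin{equation}\label{conc}
\P\big[|h_t(x)-P_th_0(x)|>\tfrac12\sqrt\mu\log^2\mu\text{ for some }t\leq\mu^2\big]\leq e^{-c\log^4\mu}.
\end{equation}
We use two known facts about the exclusion process with an arbitrary deterministic initial state. First, $|{\rm Cov}(\zeta_t(x),\zeta_t(x'))|\leq Ct^{-1/4}$ for $x\neq x'$ \cite{FPSV91}. Second, $\P[\zeta_t=j\text{ on }A]\leq\prod_{x\in A}\P[\zeta_t(x)=j]$ for $j=\pm1$ \cite[Section~VIII.1]{Lig85}.

\begin{lemma}[Clean interfaces]\label{L:stair}
The rates $r_0$ satisfy (B), (C), (M) and (T).
\end{lemma}

\begin{proof}
Property (B) is trivial. Property (C) and the bound on $b_L$ follow from (\ref{ssep}) and (\ref{conc}). By (\ref{ssep}), up to a negligible error,
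\[
v_L(f)=L^{-2}\int_0^{L^2}\sum_xP_{L^2-t}(0,x)\big(1-\E[\zeta_t(x-1)\zeta_t(x)]\big)dt.
\]
Since $|\E\zeta_t|\leq Ct^{(\alpha-1)/2}$, the first fact gives $v_L(f)=1+O(L^{-1/2})$.

For (T), let $h\leq h'$ be the two staircases and $g:=h'-h$. We may assume $\vartheta\leq1$. It is likely that on $|x|\leq\frac12L\log^5L$ and for $L\leq t\leq L^2$, we have $g\leq5\sqrt L\log^2L$ and each interval of length $\log^3L$ contains a local extremum of $h$. Here we used the second fact. Also, each finite component of $\{g>0\}$ contains a local maximum of $h'$. So each point with $g>0$ lies within distance $\log^3L$ of a point where $g$ jumps at rate at least $\frac12$. For bounded $\psi$ with $|\nabla\log\psi|\leq1/L$, this implies
\[
\mathcal Le^{-\li\psi,g\re}\geq e^{-\li\psi,g\re}\Big\li-\tfrac12\Delta\psi+\frac{c\,\psi^2}{\sqrt L\log^5L},\,g\Big\re.
\]
Take $\psi_t:=L^{-3/2}\chi_t$, where
\[
\chi_{L^2}(x)=L^{3/2}e^{-|x|/(L\log^2L)},\qquad
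\partial_t\frac1{\chi_t}=\frac{C}{L^2\chi_t}-\frac{c}{L^2\log^5L}.
\]
Then $e^{-\li\psi_t,g_t\re}$ is a submartingale on $[L,L^2]$, up to a negligible error. Moreover $\chi_L\leq C\min(\log^5L,\chi_{L^2})$, so $\E\li\psi_L,g_L\re\leq C(\vartheta+L^{-1/2})\log^8L$. Hence
\begin{equation}\label{coal}
\P\big[g_{L^2}\neq0\text{ somewhere on }|x|\leq L\log^2L\big]\leq C(\vartheta+L^{-1/2})\log^8L.
\end{equation}
If $g_{L^2}$ vanishes on this interval, then by (\ref{ssep}) the conditional mean of $g_t$ is at most $e^{-c\log^4L}$ on $|x|\leq2L$ up to time $2L^2$. The rate at which $g(x)$ leaves zero is at most $g(x-1)+g(x+1)$. So with conditional probability $1-e^{-c\log^4L}$, $g$ vanishes on $|x|\leq L$ throughout $[L^2,2L^2]$.
\end{proof}

\subsection{Overhangs}

It remains to prove (I), where the initial state is arbitrary between the two staircases. Put $S:=S_L$ and $B:=L^\alpha\log^9L$. We call a column \emph{rough} if the configuration does not coincide with a staircase on the columns within distance $3B$ of it.

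\begin{lemma}[Overhangs become rare]\label{L:over}
Start the process from a deterministic configuration. Assume that at each time $t\leq L^{1.9}$, the following hold with probability at least $1-L^{-20}$. On the columns $|x|\leq3S\log^2L$, $X_t$ is $+1$ for $y\leq-B$ and $-1$ for $y\geq B$. On $|x|\leq2$, it coincides with a staircase. Then at some deterministic time $t\leq L^{1.9}$, the expected number of rough columns with $|x|\leq10S$ is at most $L^{0.97}$.
\end{lemma}

\begin{proof}
We mix the initial law with a tiny multiple of the uniform product law, so that all finite patterns have positive probability. Let $\Lambda_k:=[-k,k]^2$ in the original coordinates, and let $\pi$ be the law of $X_t$ on $\Lambda_k$. For $z\in\Lambda_k$, put
\[
\Gamma_z(\sigma):=\E[r_0(z,X_t);X_t=\sigma\text{ on }\Lambda_k],\qquad
\Ei^k_z:=\sum_\sigma\Big(\sqrt{\Gamma_z(\sigma)}-\sqrt{\Gamma_z(\sigma^z)}\Big)^2.
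\]
By convexity, $\Ei^k_z$ increases with $k$. Let $D_k:=\sum_{z\in\Lambda_{k-1}}\Ei^k_z$, let $H_k$ be the expected number of disagreeing neighbour pairs in $\Lambda_k$, and let
\[
F_k:=\sum_\sigma\pi(\sigma)\log\pi(\sigma)+bH_k,\qquad b:=20\log L.
\]
A bar denotes the sum over $k\geq1$ with weights $S^{-1}e^{-k/S}$. A configuration is determined by its disagreeing pairs and one spin. So the Gibbs variational principle gives $F_k\geq-\log2-Ck^2e^{-b}$, and hence
\begin{equation}\label{Fbd}
\tfrac14\leq\bar F+1\leq b\bar H+1.
\end{equation}

\emph{Step 1: entropy production.} This step follows \cite{HS77}. In $dF_k/dt$, the flip $\sigma\mapsto\sigma^z$ contributes $\Gamma_z(\sigma)[\log(\pi(\sigma^z)/\pi(\sigma))+b\,\delta H]$, where $\delta H$ is the change in the number of disagreeing pairs. For $z\in\Lambda_{k-1}$, a flip at a tie and its reverse together contribute at most $-c(\sqrt{\pi(\sigma)}-\sqrt{\pi(\sigma^z)})^2$. A flip with $\delta H<0$ contributes at most $\varrho(e^{-b}\pi(\sigma^z)-\pi(\sigma))$, since $\log s\leq s-1$.

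For $z$ on the boundary, we pair $\sigma$ with $\sigma^z$, where $\Gamma_z(\sigma)\geq\Gamma_z(\sigma^z)$. By the same inequality, the pair contributes at most $5b(\Gamma_z(\sigma)-\Gamma_z(\sigma^z))+\varrho e^{-b}\pi(\sigma^z)$. Only sites with a disagreeing neighbour can flip, so Cauchy--Schwarz gives
\[
\frac{dF_k}{dt}\leq-cD_k+Cb\sqrt{(D_{k+1}-D_k)(H_{k+1}-H_{k-1})}+Ck^2L^{-20}.
\]
Summing with the weights, and using Cauchy--Schwarz and summation by parts, we get
\begin{equation}\label{HS}
\frac{d\bar F}{dt}\leq-c\bar D+Cb^2S^{-2}\bar H+L^{-10}.
\end{equation}

\emph{Step 2: caps and tips.} In this step and the next, $k\leq S\log^2L$ and $D:=D_{k+CB}$. We count objects in the columns $|x|\leq2k+O(B)$, and omit additive errors of total size $O(1)$ from the exceptional events.

A \emph{cap} is a segment of equal spins along one of the original axes, such that the two sites beyond its ends and all sites along one of its sides have the opposite spin. Its length is $O(B)$. We can flip its sites one by one, starting from one end. Each of these flips has rate at least $\frac12$, and the last has $\delta H<0$. Telescoping $\sqrt\pi$ along this path bounds $\pi(\sigma)$ by $CB$ times the sum of the corresponding terms of $D$. Each term occurs in $O(B)$ paths. So the expected number of caps is at most $CB^2D$.

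A site in column $x$ is a \emph{left tip} if it disagrees with both its neighbours in column $x-1$, and a \emph{right tip} if it disagrees with both in column $x+1$. Draw the usual contours on the dual lattice. At a vertex of degree four, join the two edges on the left and the two on the right. Each tip then gives a turn of a contour. Follow the contour upwards from there. As long as the turns alternate in direction, $y$ increases. So within $O(B)$ steps there are two successive turns in the same direction, and these bound a cap. Hence each tip lies within distance $O(B)$ of a cap, and each cap accounts for $O(B)$ tips. The expected number of tips is at most $CB^3D$.

\emph{Step 3: the number of layers.} Let $n(x)$ be the number of disagreeing pairs between columns $x$ and $x+1$. Let $T_-(x)$ and $T_+(x)$ be the numbers of left and right tips in column $x$. Inspecting the unit squares centred in column $x$ gives $n(x)-n(x-1)=2T_-(x+1)-2T_+(x-1)$. Near $x=0$ we have $n=1$ and there are no tips. So for $x>0$,
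\[
n(x)-1=2\sum_{i=1}^x\big(T_-(i)-T_+(i)\big)+2T_-(x+1)+2T_+(x),
\]
and similarly for $x<0$.

A flip at a tie turns a left tip at $z$ into a right tip at $z$, and conversely. The probability that $z$ has more than two disagreeing neighbours is at most $C\Ei_z$. So the probabilities that $z$ is a left tip and a right tip differ by at most $C\Ei_z+C(\Ei_z\P[z\text{ is a tip}])^{1/2}$. By Step~2, these bounds sum to at most $CB^{3/2}D$. Therefore
\begin{equation}\label{layers}
\sum_{|x|\leq2k}\E[n(x)-1]\leq C(kB^{3/2}+B^3)D_{k+CB}.
\end{equation}
In particular, $\bar H\lesssim S+SB^{3/2}\bar D$.

\emph{Step 4: conclusion.} Suppose that $\bar D>L^{-0.8}$ throughout $[0,L^{1.9}]$. Then $\bar H\lesssim L^{1.8}\bar D$. By (\ref{Fbd}) and (\ref{HS}), $\bar F+1$ then decays exponentially at rate at least $L^{-1.81}$. Its initial value is at most $L^3$, so this contradicts (\ref{Fbd}).

So at some time $\bar D\leq L^{-0.8}$, and hence $D_{20S}\leq CL^{-0.8}$. By (\ref{layers}), the expected number of columns with $|x|\leq10S$ and $n(x)>1$ is then at most $L^{0.96}$. By Step~2, the expected number of such columns within distance $CB$ of a cap is at most $L^{0.71}$. Around any other column there are no tips, so $n=1$ on its $3B$-neighbourhood. Such a column is not rough.
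\end{proof}

\begin{lemma}[Invasion without noise]\label{L:inv}
The rates $r_0$ satisfy (I).
\end{lemma}

\begin{proof}
All exceptional events in this proof have probability at most $e^{-c\log^3L}$. Let $h\leq h'$ be the staircases started from $[f^-]$ and $[f^+]$, so that $X$ lies between them. After a vertical translation, (\ref{conc}) shows that both stay in $(-B+1,B-1)$ on $|x|\leq4S\log^2L$ up to time $2L^2$.

Consider $\log^3L$ disjoint intervals of length $L\log^3L$ in $[-S/2,S/2]$. By (\ref{coal}), for each of them, with probability at least $\frac12$ we have $h=h'$ at time $L^2$ within distance $L\log^2L$ of its centre. Up to an exceptional event, these events coincide with independent ones. Indeed, let $\tilde h$ be obtained by resampling the Poisson points outside the interval. Monotonicity and (\ref{ssep}) give $\mathcal L|h-\tilde h|\leq\frac12\Delta|h-\tilde h|$ inside it, so $\E|h-\tilde h|\leq e^{-c\log^4L}$ near the centre. The same holds for $h'$. So one of the events occurs, say with centre $x_0$. As in the proof of Lemma~\ref{L:stair}, $X$ then coincides with a staircase near $x_0$ throughout $[L^2,2L^2]$.

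Put $T:=L^{2-18\iota}$, and take $\log^3L$ successive time intervals of length $L^{1.9}$ in $[2L^2-2T,2L^2-T]$. By Markov's inequality, outside an exceptional event, the assumptions of Lemma~\ref{L:over}, centred at $x_0$, hold conditionally at the start of each. So each interval has conditional probability at least $\frac12$ of providing a time at which at most $2L^{0.97}$ of the columns $|x|\leq9S$ are rough. Let $\tau$ be the first such time.

Let $k^+$ be the lowest staircase above $X_\tau$ and $k^-$ the highest staircase below it. They agree in all columns that are not rough, so $\sum_{|x|\leq9S}(k^+-k^-)\leq L^{1.48}$. With $t:=2L^2-\tau\in[T,2T]$, it follows that on $|x|\leq4S$,
\[
P_t(k^+-k^-)\leq L^{0.49},\qquad|\nabla P_tk^+|\leq CB/\sqrt T\leq L^{\alpha-1+10\iota}.
\]
By (\ref{conc}), after time $t$ the staircases started from $k^\pm$ are within $\tO(T^{1/4})\ll\theta_L$ of $P_tk^\pm$. This proves (I).
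\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:base}]
Lemmas \ref{L:stair} and \ref{L:inv} prove the five properties for $r_0$ and all $L\geq L_0$, with room to spare in (M) and in the probabilities. For $L\leq L_1$, each property concerns a bounded time and a bounded set of columns. Over any bounded set of columns, the initial interfaces lie in a bounded region after a vertical translation. Here we take $\vartheta\leq1$ in (T).

By finite speed of propagation, the relevant events and truncated heights are therefore determined, up to an arbitrarily small probability, by the Poisson points in a fixed finite box. With probability $1-O(\eps)$, none of these points has $U$ within $\eps$ of $0$, $\frac12$ or $\varrho$. In that case they act in the same way for $r$ and $r_0$.
\end{proof}

\end{document}
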